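\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{para}[subsection]{}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\AP}{\overline{\mathcal{AP}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
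\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\cEx}{\mathcal Ex}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title{Deformations of stable semiabelic pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We compare Alexeev's compactification of the moduli of principally polarized abelian varieties of dimension $g$ with the moduli of pairs carrying no group action. Forgetting the action is an open immersion over $\Z$ if $g\le4$. If $g\ge5$, its image is not open in any characteristic. Over $\C$, Alexeev's space is therefore a union of connected components of the moduli of stable pairs exactly when $g\le4$.
\end{abstract}

\section*{Contents}

\noindent \S\ref{s:cmp1}. Comparison with stable pairs, I

\noindent \S\ref{s:pav}. Dicings, and periodic pavings of rank at most four

\noindent \S\ref{s:wt}. The torus action on first order deformations

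\noindent \S\ref{s:lift}. Lifting the semiabelian action

\noindent \S\ref{s:five}. A deformation which destroys the action

\noindent \S\ref{s:cmp2}. Comparison with stable pairs, II

\section*{Introduction}

By a theorem of Grothendieck (\cite{GIT} Theorem 6.14), the group law of an abelian variety extends to every smooth projective deformation with a section. We study how far this remains true at the boundary of the moduli space.

Alexeev \cite{A1} compactified the moduli of principally polarized abelian varieties by pairs $(X,\Theta)$ on which a semiabelian variety acts. His model was the notion of stable pair of Koll\'ar, Shepherd-Barron and himself, but in his moduli problem the action is part of the data and has to deform with the pair. The moduli of stable pairs, now available in all dimensions in characteristic zero (\cite{Ko}), impose no such condition. This leaves the question whether the two theories agree, that is, whether Alexeev's space is a union of connected components of the moduli of stable pairs. We prove that it is if and only if $g\le4$ (Theorem \ref{t:main} and Corollary \ref{c:main}). In every dimension, the action does extend to all deformations of the pairs of toric rank at most four, and of the compactified Jacobians of stable curves with their theta divisors.

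To our knowledge, the question had not been settled before. Olsson \cite{Ol} describes the normalization of the main component of Alexeev's space by adding log structures to the data. Nakamura \cite{Na} constructs semiabelian actions on certain generically smooth families of degenerate abelian varieties. Deformations with no prescribed action were computed by Christophersen \cite{Ch} for the Stanley--Reisner surfaces of equivelar triangulated tori, using his work with Altmann \cite{AC}. Our Lemma \ref{l:polygon} is a case of the computations in \cite{AC}. Periodic triangulations of rank at most four were enumerated by Dutour Sikiri\'c and Garber \cite{DG}; we prove directly the two properties of them which we need. The polytope used in Section \ref{s:five} is classical in the theory of Delaunay polytopes and hypermetric inequalities (see \cite{DL}).

The positive results come from showing that a first order deformation which is not invariant under the torus must propagate forever along a line in the associated periodic paving, and that no such line exists. Sections \ref{s:pav}, \ref{s:wt} and \ref{s:lift} carry this out. Section \ref{s:five} is independent of them:
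$$\ref{s:cmp1}\Rightarrow\ref{s:pav}\Rightarrow\ref{s:wt}\Rightarrow\ref{s:lift}\Rightarrow\ref{s:cmp2},\qquad
\ref{s:cmp1}\Rightarrow\ref{s:five}\Rightarrow\ref{s:cmp2}.$$

\section{Comparison with stable pairs, I}\label{s:cmp1}

This section collects what we use from Alexeev's theory and states the results. The letter $k$ always denotes an algebraically closed field, of any characteristic.

\begin{para}
A \emph{stable semiabelic pair} over $k$ consists of a connected seminormal projective variety $X$, an action on $X$ of a semiabelian variety $G$ of the same dimension, and an ample effective Cartier divisor $\Theta$. It is required that there are finitely many orbits, that the stabilizers are tori, and that $\Theta$ contains no orbit. A family consists of a flat proper scheme, an action of a semiabelian scheme, and a relative effective Cartier divisor, with geometric fibers of this kind (\cite{A1} 1.1.5, 1.1.9, 1.1.15).

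Let $\AP_g$ be the stack of those pairs which have the numerical type of a principally polarized abelian variety of dimension $g$. It is a proper algebraic stack over $\Z$ (\cite{A1} Theorem 1.2.16 and \S5.10). The closure of the locus of abelian varieties is its \emph{main component}. There are other irreducible components already for $g=4$ (\cite{A2}).

Let $\cP$ be the stack of all pairs $(X\to S,\Theta)$, where $X\to S$ is flat, proper and of finite presentation, and $\Theta$ is a relatively ample relative effective Cartier divisor. By the theory of Hilbert schemes, it is algebraic and locally of finite type over $\Z$. Forgetting the action defines a morphism
$$f\colon \AP_g\to\cP.$$
\end{para}

\begin{para}
Let $M$ be a free abelian group of rank $r$. A \emph{paving of rank $r$} is a locally finite face-to-face decomposition $\Delta$ of $M_\R$ into polytopes which has vertex set $M$ and is invariant under translation by $M$. The cells of dimension $r$, $r-1$, $r-2$ are called \emph{maximal cells}, \emph{walls}, \emph{ridges}, respectively. For a cell $F$, let $M_F\subset M$ be the group of vectors parallel to $F$. The cells containing $F$ define a complete fan $\Sigma_F$ in $(M/M_F)_\R$.

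Let $\mathcal H$ be a finite set of nonzero elements spanning $\Hom(M,\Z)$, such that any $r$ linearly independent elements of $\mathcal H$ form a basis. The hyperplanes $h=n$ ($h\in\mathcal H$, $n\in\Z$) cut out a paving. A paving of this form is called a \emph{dicing}.
\end{para}

\begin{para}\label{structure}
Let $(G,X,\Theta)$ be a $k$-point of $\AP_g$. Write $0\to T\to G\to A\to0$ with $T$ a torus and $A$ an abelian variety. Let $M$ be the character group of $T$; its rank is the \emph{toric rank}. The classification in \cite{A1} \S\S4.3, 5.2--5.4 attaches to the pair a paving $\Delta$ of $M_\R$ with the following properties.

(a) There is a $G$-equivariant \'etale Galois covering $\tilde X\to X$ with group $M$. The $G$-orbits $O_F$ in $\tilde X$ correspond to the cells $F$ of $\Delta$, compatibly with closure relations and with the action of $M$. The stabilizer of $O_F$ is the subtorus $T_F$ with character group $M/M_F$.

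(b) The closure $X_F$ of $O_F$ in $\tilde X$ is a locally trivial bundle over an $A$-torsor, whose fiber is the normal projective toric variety of the polytope $F$. On this fiber, $\cO(\Theta)$ induces the polarization defined by $F$. We write $\nu_F\colon X_F\to X$ for the natural finite morphism.

(c) The union $U_F$ of the orbits $O_{F'}$ with $F'\supset F$ is open, and
$$U_F\cong G\times^{T_F}\Spec R_F,\qquad R_F=\bigoplus_{w\in M/M_F}R_{F,w}.$$
Here each $R_{F,w}$ has dimension one, and $R_{F,w}R_{F,w'}\ne0$ if and only if $w$ and $w'$ lie in a common cone of $\Sigma_F$.

We also use two sources of examples.

(d) The Delaunay paving of any positive definite integral quadratic form of rank $g$ occurs for a $k$-point of the main component with $G=T$. This is Mumford's construction (\cite{AN}, \cite{A1} \S5.7).

(e) For a stable curve of genus $g$, the compactified Jacobian in degree $g-1$ with its theta divisor is a point of $\AP_g$. Its paving is the dicing of the first homology of the dual graph by the edge coordinates (\cite{A3} \S5).
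\end{para}

The next theorem and its corollary are proved in Section \ref{s:cmp2}.

\begin{thm}\label{t:main}
$(1)$ On the open substack of $\AP_g$ where the toric rank is at most $4$, the morphism $f$ is an open immersion. In particular, $f$ is an open immersion if $g\le4$.

\medskip

$(2)$ For every $g$, the morphism $f$ is \'etale at each point whose paving is a dicing. In particular, it is \'etale at the compactified Jacobian of every stable curve.

\medskip

$(3)$ Let $g\ge5$. Over any $k$, there is a family $\bA^1_k\to\cP$ whose fiber at $0$ comes from the main component of $\AP_g$, and whose other fibers admit no structure of a stable semiabelic pair.
\end{thm}

\begin{para}\label{ksba}
For rational $\varepsilon>0$, let $\cP^\varepsilon\subset\cP_\C$ be the locus where $X$ is Gorenstein, $\omega_X$ is numerically trivial, and $(X,\varepsilon\Theta)$ is semi log canonical. It is open by inversion of adjunction, and separated by the uniqueness of stable limits. In the moduli stack of stable pairs with floating coefficient, it is the open locus where $K_X$ and $\Theta$ are Cartier and $K_X$ is numerically trivial. We refer to \cite{Ko} for these facts.

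For a $\C$-point of $\AP_g$, the variety $X$ is Cohen--Macaulay, and $(X,\varepsilon\Theta)$ is semi log canonical for small $\varepsilon$ (\cite{A4} \S\S4, 5). An invariant form of top degree on $G$ gives logarithmic forms on the components of $\tilde X$, with opposite residues along each wall. It thus trivializes $\omega_X$ in codimension one, and hence everywhere. As $\AP_g$ is quasi-compact, $f$ maps $\AP_{g,\C}$ into $\cP^\varepsilon$ for all small $\varepsilon$.
\end{para}

\begin{cor}\label{c:main}
For small $\varepsilon$, the morphism $f$ identifies $\AP_{g,\C}$ with a union of connected components of the moduli stack of stable pairs $(X,\varepsilon\Theta)$ if and only if $g\le4$.
\end{cor}

\section{Dicings, and periodic pavings of rank at most four}\label{s:pav}

Here we isolate a combinatorial condition on a paving, and check it in the two cases which appear in Theorem \ref{t:main}.

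\begin{para}\label{exit}
Consider a smooth complete fan in a lattice of rank two. We identify a ray with its primitive generator. If $u',u''$ are the neighbors of a ray $u$, define the integer $c(u)$ by
$$u'+u''=c(u)\,u.$$

Let $\Delta$ be a paving such that $\Sigma_\rho$ is smooth for every ridge $\rho$, and let $0\ne m\in M$. Let $F$ be a wall with $m\in M_F$, let $\rho$ be a facet of $F$, and let $u$ be the ray of $\Sigma_\rho$ given by $F$. The image $\bar m$ of $m$ in $M/M_\rho$ is a multiple of $u$. We call $\rho$ an \emph{exit} of $F$ if this multiple is negative, that is, if $m$ points out of $F$ along $\rho$.

The exit is \emph{open} if $\bar m=-u$, $c(u)=1$, and $\Sigma_\rho$ has exactly four rays. In this case, smoothness forces the fourth ray to be $-u$. The wall corresponding to $-u$ lies in the hyperplane of $F$, and we call it the \emph{continuation} of $F$ through $\rho$.

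An \emph{$m$-stream} is a nonempty set $\cW$ of walls parallel to $m$, such that every exit of every $F\in\cW$ is open and the continuation of $F$ through it belongs to $\cW$.
\end{para}

\begin{defn}
A paving is \emph{rigid} if it satisfies the following conditions.

(R1) The differences of the vertices of each maximal cell generate $M$.

(R2) For each ridge $\rho$, the fan $\Sigma_\rho$ is smooth, and $c(u)\le1$ for all its rays $u$.

(R3) There is no $m$-stream for any $m\ne0$.
\end{defn}

\begin{thm}\label{t:rigid}
All dicings, and all pavings of rank at most $4$, are rigid.
\end{thm}

The case $r\le1$ is clear, so we assume $r\ge2$ until the end of the section.

\begin{para}
We begin with a dicing. Let $F'$ be a facet of a cell $F$. Up to the sign of $h\in\mathcal H$, we have $h=n$ on $F'$, $n\le h\le n+1$ on $F$, and $h=n+1$ at some vertex of $F$. By induction on the dimension, the differences of the vertices of $F$ generate $M_F$. This gives (R1).

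Let $\rho$ be a ridge. Among the elements of $\mathcal H$ vanishing on $M_\rho$, any two nonproportional ones form a basis of $\Hom(M/M_\rho,\Z)$. So, in a suitable basis, the rays of $\Sigma_\rho$ are either $\pm e_1,\pm e_2$, with all $c(u)=0$, or $\pm e_1,\pm e_2,\pm(e_1+e_2)$, with all $c(u)=1$. This gives (R2), and shows that no exit is open. A wall parallel to $m$ has an exit because it is bounded. Hence (R3) holds.
\end{para}

For rank at most four, we first treat triangulations.

\begin{lem}\label{l:tri}
Let $\Delta'$ be a paving by simplices, of rank $2\le r\le4$.

$(1)$ The vertices of each maximal simplex form an affine basis of $M$.

$(2)$ $\Delta'$ satisfies {\rm (R2)}.
\end{lem}

\begin{proof}
(1) Let $S$ be a maximal simplex with vertices $v_0,\dots,v_r$, and let $\Lambda$ be the lattice generated by their differences. Suppose that $w\in M\setminus\Lambda$. Write $w=\sum w_iv_i$ with $\sum w_i=0$. Let $a_i\in[0,1)$ be the fractional part of $w_i$, and put $n(w)=\sum a_i$, a positive integer. We make two observations, valid for every such $w$.

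1. We have $n(w)\ne1$. Otherwise $\sum a_iv_i$ is a lattice point of $S$ which is not a vertex.

2. If $n(w)=2$, then $a_i+a_j<1$ for all $i\ne j$. Otherwise the positive coefficients of $w'=\sum_l a_lv_l-v_i-v_j$ have sum at most $1$, so that $w'\in S-S$. Then $S$ and $S+w'$ meet, and hence have a common vertex. This gives $w'\in\Lambda$, although $w'\equiv w\bmod\Lambda$.

Since $n(w)+n(-w)\le r+1\le5$, we may assume that $n(w)=2$. By 2, any four of the $a_i$ have sum less than $2$, and so do fewer. Hence $r=4$ and all $a_i$ are positive. Let $a_0$ be the largest. Then $a_i<1/2$ for $i\ge1$. The fractional parts for $-2w$ at these indices are $1-2a_i>0$, with sum $2a_0$. In particular $-2w\notin\Lambda$. If $a_0\le1/2$, then $n(-2w)=1$, contrary to 1. If $a_0>1/2$, then $n(-2w)=2$ and $(2-2a_0)+(1-2a_1)>1$, contrary to 2.

(2) The fans are smooth by (1). Let $F$ be a wall with vertices $v_1,\dots,v_r$. Let $S,S'$ be the maximal simplices containing $F$, with remaining vertices $v,v'$. These have lattice heights $1,-1$ over the hyperplane of $F$. Write
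$$z:=v+v'=\sum c_iv_i,\qquad\sum c_i=2.$$
At the ridge of $F$ opposite to $v_i$, the ray $u$ given by $F$ has $c(u)=c_i$. So we must show that all $c_i\le1$.

Let $K$ be the convex hull of $F$ and $z-F$. It is a centrally symmetric lattice polytope of dimension $r-1$. Suppose that a lattice point $y$ has the form
$$y=sq+(1-s)(z-p),\qquad p,q\in F,\quad0<s<1.$$
Then
$$sv+(1-s)p=sq+(1-s)v'+(v-y),$$
so that $S$ and $S'+v-y$ meet at height $s$. The only vertex of $S$ at height $1$ is $v$, and the only vertex of $S'+v-y$ at height $0$ is $z-y$. Their common face is therefore the edge joining these two vertices. It follows that $p=z-y$, and so $q=y$.

We deduce that every lattice point $y$ of $K$ is a vertex of $K$. If not, write $y$ as a convex combination of vertices of $K$, all different from $y$, and group these into vertices of $F$ and vertices of $z-F$. By the preceding paragraph, $y$ is a convex combination of the vertices in one group alone. This is impossible, since the lattice points of $F$ and of $z-F$ are their vertices. In particular, distinct lattice points of $K$ are distinct modulo $2$.

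Suppose that $z-v_i=v_j$ for some $i,j$. Then $i\ne j$, because the center of $K$ is not a vertex. So $z=v_i+v_j$ and we are done. Otherwise $K$ has $2r$ vertices, whence $2r\le2^{r-1}$ and $r=4$. By Howe's theorem (\cite{Sc}), a three-dimensional lattice polytope whose only lattice points are its vertices lies between two consecutive lattice planes. By parity each of the two planes contains exactly four vertices of $K$, and these form a unit parallelogram. The central symmetry exchanges the two parallelograms, so they are translates of each other, and $K$ is a unit cube.

The vertices of $F$ contain one point from each antipodal pair of this cube. Of the sixteen such choices, six are faces, two are tetrahedra of index two, and eight consist of a vertex and its three neighbors. By (1), $F$ is of the last kind. After renumbering, $z=v_1+v_2+v_3-v_4$.
\end{proof}

\begin{para}\label{refine}
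Now let $\Delta$ be any paving of rank $2\le r\le4$. For a real quadratic form $Q$ on $M_\R$, define a function $\phi$ as follows. On each cell, $\phi$ is the largest convex function which agrees with $Q$ at the vertices. These functions agree on common faces, and
\begin{equation}\label{eq:quasi}
\phi(x+y)=\phi(x)+B(x,y)+Q(y)\qquad(x\in M_\R,\ y\in M),
\end{equation}
where $B(x,y)=Q(x+y)-Q(x)-Q(y)$.

Let $\sum a_iv_i=0$, $\sum a_i=0$ be a minimal affine dependence among vertices of a cell. There is a product of two affine functions which vanishes at all of the $v_i$ but one. Hence $Q\mapsto\sum a_iQ(v_i)$ is a nonzero linear functional. Up to scalars only finitely many functionals arise, so we can choose a \emph{negative definite} $Q$ on which none of them vanishes. The domains of linearity of $\phi$ in each cell are then simplices. They form a paving $\Delta'$ which refines $\Delta$.
\end{para}

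\begin{para}\label{R12}
Condition (R1) for $\Delta$ follows from Lemma \ref{l:tri} (1).

For (R2), let $\rho$ be a ridge of $\Delta$, and let $\rho'\subset\rho$ be a ridge of $\Delta'$. The fan $\Sigma_{\rho'}$ of $\Delta'$ refines $\Sigma_\rho$. Suppose that a two-dimensional cone of $\Sigma_\rho$ contains the rays $u_0,\dots,u_{l+1}$ of $\Sigma_{\rho'}$, in this order. As the cone is strictly convex, $c(u_j)\ge1$ for $1\le j\le l$. So $c(u_j)=1$ by Lemma \ref{l:tri} (2). If $l\ge2$, then $u_0+u_3=0$, which is absurd. Thus either $l=0$, or $l=1$ and $u_1=u_0+u_2$.

It follows that $\Sigma_\rho$ is smooth. Moreover, inserting the ray $u_0+u_2$ raises each of $c(u_0)$ and $c(u_2)$ by one. So $c(u)\le1$ holds in $\Sigma_\rho$ as well, and if $c(u)=1$ in $\Sigma_\rho$, then the two cones adjacent to $u$ are not subdivided in $\Sigma_{\rho'}$.
\end{para}

\begin{para}
It remains to prove (R3). Assume that $\cW$ is an $m$-stream. Take $F\in\cW$, with affine span $H$, and a very general point $x\in F$. The half line $x+tm$ ($t\ge0$) stays in the union of the walls of $\cW$ contained in $H$. It avoids the cells of $\Delta'$ of codimension at least three, and meets the ridges of $\Delta'$ at a discrete set of times.

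Choose $e\in M$ of lattice height one with respect to $M_F$. At all other times $t$, put
$$D(t)=\partial_m\phi(x+tm),\qquad J(t)=\partial_e\phi(x+tm)+\partial_{-e}\phi(x+tm),$$
where $\partial$ denotes the one-sided directional derivative. Both functions are locally constant, and $J$ does not depend on $e$. By \eqref{eq:quasi},
$$D(t+1)=D(t)+2Q(m),\qquad J(t+1)=J(t).$$
Since $Q(m)<0$, we reach a contradiction once we show that $D-J$ is nondecreasing.
\end{para}

\begin{para}
Consider the moment at which the half line crosses a ridge $\rho'$ of $\Delta'$. Near this point, up to an affine function, $\phi$ is the pullback of a function $\psi$ which is linear on the cones of $\Sigma_{\rho'}$. The half line arrives along a ray $u$ and leaves along the ray $-u$, and $\bar m=-\mu u$ with $\mu\ge1$. The jump of $D$ is
$$\mu\kappa,\qquad\text{where}\quad\kappa=\psi(u)+\psi(-u).$$

Let $u',u''$ be the neighbors of $u$ in $\Sigma_{\rho'}$, so that $u'+u''=cu$ with $c\le1$. Let $\lambda',\lambda''$ be the linear functions which agree with $\psi$ on the two cones adjacent to $-u$, on the side of $u'$ and of $u''$, respectively. We compute $J$ with $u'$ as the image of $e$. Its values before and after the crossing are
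$$\psi(u')+\psi(u'')-c\,\psi(u)\qquad\text{and}\qquad\lambda'(u')+\lambda''(u'')+c\,\psi(-u).$$
There are two cases.

1. The point is interior to a wall of $\Delta$. Then $\psi$ is convex on both closed half planes bounded by $\R u$. Hence $\lambda'(u')\le\psi(u')$, $\lambda''(u'')\le\psi(u'')$, and $\kappa\ge0$. The jump of $J$ is at most $c\kappa\le\mu\kappa$.

2. The point lies on a ridge $\rho$ of $\Delta$. Then $\rho$ is an open exit, so $\mu=1$. By the last sentence of \ref{R12}, the rays of $\Sigma_\rho$ are $u,u',-u,u''$, and $c=1$. The function $\psi$ is convex on the cone spanned by $u',-u$ and on the cone spanned by $u'',-u$. Hence again $\lambda'(u')\le\psi(u')$ and $\lambda''(u'')\le\psi(u'')$. The jump of $J$ is at most $\kappa=\mu\kappa$.

In both cases $D-J$ does not decrease. Theorem \ref{t:rigid} is proved.
\end{para}

\section{The torus action on first order deformations}\label{s:wt}

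For a $k$-scheme $Y$ with cotangent complex $L_Y$, let $\Ex(Y)=\Ext^1(L_Y,\cO_Y)$ be the space of first order deformations. Let $\cEx_Y$ be the corresponding sheaf, and let $\cT_Y$ be the sheaf of derivations. We keep the notation of \ref{structure}, and write $\fg$, $\ft$, $\ft_F$ for the Lie algebras of $G$, $T$, $T_F$.

\begin{thm}\label{t:wt}
Let $(G,X,\Theta)$ be a $k$-point of $\AP_g$ whose paving is rigid.

$(1)$ The map $\fg\to H^0(X,\cT_X)$ is bijective.

$(2)$ $G$ acts trivially on $\Ex(X)$.
\end{thm}

The proof occupies \ref{seq}--\ref{end}. The local computation used in \ref{end} is given afterwards, in Lemma \ref{l:polygon}.

\begin{para}\label{seq}
Let $P$ and $F$ run over the maximal cells and the walls modulo $M$, respectively. There are $G$-equivariant exact sequences
\begin{gather}
0\to\cO_X\to\bigoplus_P\nu_{P*}\cO_{X_P}\to\bigoplus_F\nu_{F*}\cO_{X_F},\label{eq:O}\\
0\to\cT_X\to\bigoplus_P\nu_{P*}\cO_{X_P}\otimes\fg\to\bigoplus_F\nu_{F*}\cO_{X_F}\otimes\fg/\ft_F,\label{eq:T}
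\end{gather}
in which the last map takes the difference of the restrictions from the two sides of a wall.

We check this on $\tilde X$. For \eqref{eq:O}, apply \ref{structure} (c) at a vertex, one weight at a time. The assertion then says that the maximal cones of a complete fan which contain a given vector are connected through the walls containing it.

For \eqref{eq:T}, recall that a derivation of a reduced ring preserves each minimal prime. At the generic point of $X_F$, the ideal of $X_F$ is the sum of two minimal primes, so a derivation preserves this ideal too. Hence it induces on each $X_P$ a derivation preserving all boundary divisors, and these agree on the $X_F$. Conversely, such a compatible family acts on $\cO_X$ by \eqref{eq:O}. Finally, the derivations of the toric bundle $X_P$ which preserve the boundary divisors form the sheaf $\cO_{X_P}\otimes\fg$, and restriction to $X_F$ is the natural map to $\cO_{X_F}\otimes\fg/\ft_F$.
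\end{para}

\begin{para}
We prove (1). By \eqref{eq:T}, a global vector field is an $M$-periodic family $\alpha_P\in\fg$ such that $\alpha_P-\alpha_{P'}\in\ft_F$ whenever $P$ and $P'$ share a wall $F$. We have to show that the family is constant. After subtracting one member, all $\alpha_P$ lie in $\ft=\Hom(M,k)$.

For an edge $[v,v']$ of $\Delta$, the value $\alpha_P(v'-v)$ does not depend on the maximal cell $P$ containing the edge. These values form a cellular $1$-cocycle on the contractible space $M_\R$. So they are the differences $\lambda(v')-\lambda(v)$ of a function $\lambda\colon M\to k$ with $\lambda(0)=0$. By periodicity, $\lambda$ is a homomorphism. By (R1), $\alpha_P=\lambda$ for all $P$.
\end{para}

\begin{para}\label{reduce}
We turn to (2). Since $\Ex(X)$ is a finite-dimensional algebraic representation of $G$ and $G/T$ is proper, it suffices to show that an element $\xi\in\Ex(X)$ of $T$-weight $m\ne0$ is zero.

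Let $X^\circ\subset X$ be the union of the orbits of codimension at most two. We use the same superscript for its inverse images in $\tilde X$, $X_P$ and $X_F$. By \eqref{eq:O}, $\cO_X$ has depth at least two along $X\setminus X^\circ$. Hence $\Ex(X)\to\Ex(X^\circ)$ is injective. Consider the exact sequence
$$0\to H^1(X^\circ,\cT_X)\to\Ex(X^\circ)\to H^0(X^\circ,\cEx_X).$$

The variety $X_P$ is Cohen--Macaulay, and $X_P\setminus X_P^\circ$ has codimension at least three. So
$$H^1(X_P^\circ,\cO)=H^1(X_P,\cO)=H^1(A,\cO).$$
The variety $X_F$ is normal, and $X_F\setminus X_F^\circ$ has codimension at least two. So $H^0(X_F^\circ,\cO)=k$. The torus acts trivially on these spaces. By \eqref{eq:T}, $H^1(X^\circ,\cT_X)$ has no nonzero vector of weight $m$. It is therefore enough to prove that every section $\sigma$ of $\cEx_{\tilde X}$ over $\tilde X^\circ$ of weight $m$ vanishes.
\end{para}

\begin{para}\label{end}
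Let $\cW$ be the set of walls $F$ such that $\sigma|_{U_F}\ne0$.

Let $E$ be a wall or a ridge, and put $Z_E=\Spec R_E$. The scheme $G\times Z_E$ is smooth and surjective over both $U_E$ and $Z_E$. Thus $\sigma|_{U_E}$ is identified with a $T_E$-invariant element of $\cO(G)\otimes\Ex(Z_E)$. Because $\sigma$ has weight $m$, this element lies in $\cO(G)\otimes\Ex(Z_E)_{\bar m}$, where $\bar m$ is the image of $m$ in $M/M_E$.

For a wall $F$, we have $Z_F=\{xy=0\}$, where $x$ and $y$ have opposite weights. So $\Ex(Z_F)$ has weight zero, and every $F\in\cW$ is parallel to $m$.

Assume that $\sigma\ne0$. By (R2), Lemma \ref{l:polygon} applies at every ridge, and its injectivity statement shows that $\cW$ is not empty. Let $\rho$ be an exit of $F\in\cW$, let $u$ be the ray of $F$ in $\Sigma_\rho$, and let $n$ be the number of rays. By the lemma, $\sigma|_{U_\rho}$ involves a basis element $\beta_{i,j}$ with $u_i=u$ and $\bar m=(j-c(u))u$. As $\rho$ is an exit,
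$$j<c(u)\le1.$$
This excludes $n\ge5$, where $j\ge1$. It excludes $n=3$, where $j\ge-1=c(u)$. Hence $n=4$, $j=0$, and $c(u)=1$, so the exit is open. Since $\beta_{i,0}=\beta_{i+2,0}$, the continuation of $F$ belongs to $\cW$.

Thus $\cW$ is an $m$-stream, contrary to (R3). This proves Theorem \ref{t:wt}.
\end{para}

\begin{lem}\label{l:polygon}
Let $\rho$ be a ridge such that $\Sigma_\rho$ is smooth, with rays $u_i$ $(i\in\Z/n)$ in cyclic order. Let $Z=\Spec R_\rho$, let $x_i\in R_\rho$ be a nonzero element of weight $u_i$, and put $Z_i=\{x_i\ne0\}$. Then $\Ex(Z)$ is spanned by classes $\beta_{i,j}$ of weight $(j-c(u_i))u_i$, where
$$j\ge-1\ \text{ if }n=3,\qquad j\ge0\ \text{ if }n=4,\qquad j\ge1\ \text{ if }n\ge5.$$
For $n=3$ the three classes $\beta_{i,-1}$ coincide, and for $n=4$ we have $\beta_{i,0}=\beta_{i+2,0}$. On $Z_i$, the class $\beta_{i,j}$ is the deformation $x_{i-1}x_{i+1}=\epsilon x_i^j$, and each class which is not one of the $\beta_{i,j}$ is trivial. In particular, the classes form a basis, and $\Ex(Z)\to\bigoplus_i\Ex(Z_i)$ is injective.
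\end{lem}

\begin{proof}
By \ref{structure} (c), $R_\rho=k[x_1,\dots,x_n]/I$ is the Stanley--Reisner ring of an $n$-gon. We have $Z_i=\Gm\times\{x_{i-1}x_{i+1}=0\}$ and $\Ex(Z_i)=k[x_i^{\pm1}]$.

If $n=3$, then $I=(x_1x_2x_3)$ and $\Ex(Z)=R_\rho/(x_1x_2,x_2x_3,x_3x_1)$; the class $\beta_{i,j}$ is $x_i^{j+1}$. If $n=4$, then $I=(x_1x_3,x_2x_4)$ and $\Ex(Z)=R_\rho/(x_1,x_3)\oplus R_\rho/(x_2,x_4)$. The assertions follow in these two cases.

Let $n\ge5$. The ideal $I$ is generated by the $x_ax_b$ with $a,b$ distinct and not adjacent, and $\Ex(Z)$ is $\Hom(I,R_\rho)$ modulo derivations. Let $\beta_{i,j}$ send $x_{i-1}x_{i+1}$ to $x_i^j$ and the other generators to zero. It is well defined because $x_lx_i=0$ for $l\notin\{i-1,i,i+1\}$, and it has the stated restrictions.

Let $\varphi\ne0$ be homogeneous for the $\Z^n$-grading. Some $\varphi(x_ax_b)$ is a nonzero multiple of a monomial, which cannot be divisible by $x_ax_b$. Up to exchanging $a$ and $b$, the degree of $\varphi$ is therefore that of $x^e/(x_ax_b)$ or of $x^e/x_a$, a fraction in lowest terms.

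In the first case, $\varphi$ kills all other generators. If $l\notin\{a,b\}$ is not adjacent to $a$, then $x_l\varphi(x_ax_b)=x_b\varphi(x_ax_l)=0$, and similarly with $b$ in place of $a$. So $x_lx^e=0$ unless $l$ is adjacent to both $a$ and $b$. At most one index has this property, so $x^e\ne1$. Since $R_\rho$ is reduced, $x^e$ is a power of $x_i$, where $\{a,b\}=\{i-1,i+1\}$. Hence $\varphi$ is a multiple of some $\beta_{i,j}$.

In the second case, $\varphi$ kills the generators not divisible by $x_a$, and $\varphi(x_ax_b)=\lambda_bx^ex_b$. Here $b$ runs over the path obtained by removing $a$ and its two neighbors from the $n$-gon. We have $\lambda_b=\lambda_{b'}$ whenever $x^ex_bx_{b'}\ne0$. The support of $e$ is empty, a vertex other than $a$, or an edge. In each case these relations connect all $b$ with $x^ex_b\ne0$. So $\varphi$ is a multiple of $x^e\partial/\partial x_a$, and its class is zero.
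\end{proof}

\section{Lifting the semiabelian action}\label{s:lift}

We pass from first order deformations to arbitrary infinitesimal ones. Only the conclusions of Theorem \ref{t:wt} are used.

\begin{prop}\label{p:lift}
Let $(G_0,X_0,\Theta_0)$ be a $k$-point of $\AP_g$ whose paving is rigid. Let $R$ be an Artinian local ring with residue field $k$, and let $X$ be a flat projective $R$-scheme with closed fiber $X_0$. Then the identity component $H$ of $\Aut(X/R)$ is smooth over $R$, and its closed fiber is $G_0$.
\end{prop}

\begin{proof}
The group $G_0$ acts freely on the open orbits, so it is a closed subgroup of $\Aut(X_0)$. It has the same Lie algebra by Theorem \ref{t:wt} (1). Since $G_0$ is smooth, it is the identity component.

We use induction on the length. Let $R'\to R$ be a surjection whose kernel has length one. Let $X'$ over $R'$ lift $X$, with corresponding group $H'$, and assume that $H$ is smooth. The isomorphism classes of flat liftings of $X$ to $R'$ form a torsor under $\Ex(X_0)$ (\cite{Il} Chapter III, \S2). The group $H(R)$ acts on this torsor, and it acts by translations because of Theorem \ref{t:wt} (2). We obtain a homomorphism
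$$o\colon H(R)\to\Ex(X_0),\qquad a\mapsto a[X']-[X'],$$
and $o(a)$ is the obstruction to lifting $a$ to $X'$.

Let $V\subset H$ be an affine open subscheme with closed fiber $V_0$, and choose a smooth lifting $V'$ over $R'$. The obstruction to lifting the tautological automorphism of $X\times V$ to $X'\times V'$ is an element
$$o_V\in\Ex(X_0)\otimes\cO(V_0).$$
Each $a\in V(R)$ lifts to a point of $V'(R')$. By functoriality, $o(a)$ is the value of $o_V$ at the reduction of $a$. Therefore $o$ factors through a homomorphism $G_0(k)\to\Ex(X_0)$, given on $V_0$ by the regular function $o_V$. This homomorphism kills the torsion points of order invertible in $k$, which are dense in $G_0$. Hence $o_V=0$.

So the inclusion $V\to H$ lifts to a morphism from $V'$ to the open subscheme of $H'$ with underlying space $V$. This morphism is an isomorphism modulo a nilpotent ideal of $R'$, and its source is flat. It is thus an isomorphism, and $H'$ is smooth.
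\end{proof}

\begin{cor}\label{c:etale}
The morphism $f$ is \'etale at each point whose paving is rigid.
\end{cor}

\begin{proof}
Let $(X,\Theta)$ be a deformation of $(X_0,\Theta_0)$ over $R$ as above. The action of the semiabelian scheme $H$ makes it an object of $\AP_g(R)$. For any other extension $G$ of $G_0$ with its action, the homomorphism $G\to H$ is an isomorphism, because it is one on the closed fiber and $G$ is flat. An isomorphism of deformations of the pair extends uniquely to the groups $H$. Hence $f$ induces an equivalence between the groupoids of deformations over every such $R$. Both stacks are locally of finite type over $\Z$, so the infinitesimal criterion applies.
\end{proof}

\section{A deformation which destroys the action}\label{s:five}

Lemma \ref{l:tri} fails in rank five. We use a cell responsible for this failure to deform one component of a degenerate abelian variety, while keeping its boundary fixed.

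\begin{thm}\label{t:five}
Let $g\ge5$. There is a family $(X_s,\Theta_s)$ in $\cP(\bA^1_k)$ with the following properties.

$(1)$ The fiber at $s=0$ comes from the main component of $\AP_g$.

$(2)$ For $s\ne0$, no smooth connected algebraic group acts on $X_s$ with finitely many orbits.
\end{thm}

We take $g=5$ until \ref{product}.

\begin{para}
Let $N$ be the set of integer vectors $(p_1,p_2,p_3;q_1,\dots,q_4)$ with coordinate sum $1$, taken modulo
$$\gamma=(2,1,1;-1,-1,-1,-1).$$
It is an affine lattice of rank five, and we identify it with $M$ by choosing an origin. It is affinely generated by the images $a_1,a_2,a_3,b_1,\dots,b_4$ of the standard basis, subject to the single relation
\begin{equation}\label{eq:circuit}
2a_1+a_2+a_3=b_1+b_2+b_3+b_4.
\end{equation}
We claim that the convex hull $P$ of these seven points is a maximal Delaunay cell.

Let $h$ run over the fourteen affine functions
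$$p_2+q_j,\qquad p_3+q_j,\qquad p_1+q_j+q_l\quad(j<l)$$
on $N$, and put $\Phi=\sum_hh(h-1)$. The functions $h$ separate the points of the real affine space, so the quadratic part of $\Phi$ is positive definite. We have $\Phi\ge0$ on $N$, with equality exactly where all $h$ take values in $\{0,1\}$. This holds at our seven points.

Conversely, take a zero of $\Phi$ in $N$, normalized by $\min_jq_j=0$. Then all $q_j$ lie in $\{0,1\}$. Let $n\le3$ be the number of those equal to $1$. If $n=0$, then all $p_i$ lie in $\{0,1\}$ and the point is one of the $a_i$. If $n\ge1$, then $p_2=p_3=0$ and $p_1=1-n$. For $n=1$ the point is one of the $b_j$. For $n=2$ or $3$, one of the functions $p_1+q_j+q_l$ takes the value $-1$. This proves the claim.
\end{para}

\begin{para}
By \ref{structure} (d), there is a point $(T,X,\Theta)$ of the main component of $\AP_5$ whose paving contains $P$. For $s\in\bA^1$, consider the integral hypersurface
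$$W_s=\{y_1y_2y_3y_4=x_1x_2x_3(x_1+sx_2+sx_3)\}\subset\bP^6.$$
Every $W_s$ contains the reduced subscheme
$$D=\{y_1y_2y_3y_4=x_1x_2x_3=0\}.$$

The singular locus of $W_0$ has codimension two, so $W_0$ is normal. By \eqref{eq:circuit}, we can therefore identify $X_P$ with $W_0$, in such a way that $\nu_P^*\cO(\Theta)=\cO(1)$ and $D$ is the complement of the open orbit. The equation of $\Theta$ pulls back to a nonzero linear form $\theta$.

Let $X'\subset X$ be the complement of the open orbit $\nu_P(O_P)$, with its reduced structure. Then $\nu_P$ induces a finite morphism $D\to X'$.
\end{para}

\begin{para}
Let $W\subset\bP^6\times\bA^1$ be the total space of the $W_s$. Pinch $W$ along the finite morphism $D\times\bA^1\to X'\times\bA^1$. Since the schemes involved are quasi-projective, the pushout
$$\cX=W\sqcup_{D\times\bA^1}(X'\times\bA^1)$$
exists as a scheme, and $W\sqcup(X'\times\bA^1)\to\cX$ is finite and surjective (\cite{Fe} Th\'eor\`eme 5.4). Hence $\cX$ is proper over $\bA^1$. In the exact sequence
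$$0\to\cO_{\cX}\to\cO_W\oplus\cO_{X'\times\bA^1}\to\cO_{D\times\bA^1}\to0,$$
the last two terms are flat over $\bA^1$. So $\cX$ is flat, and its fibers are the reduced schemes $X_s=W_s\sqcup_DX'$.

The natural morphism $X_0\to X$ is finite and bijective, and it induces isomorphisms of residue fields. It is an isomorphism because $X$ is seminormal.

The line bundles $\cO_W(1)$ and $\cO(\Theta)|_{X'}$ are identified over $D\times\bA^1$, and so they glue to a line bundle on $\cX$ (\cite{Fe} Th\'eor\`eme 2.2). It is ample, as its pullback by a finite surjection is ample. The form $\theta$ and the equation of $\Theta|_{X'}$ glue to a section, which is not a zero divisor on any fiber. We obtain a family $(X_s,\Theta_s)$ in $\cP(\bA^1_k)$ satisfying (1).
\end{para}

\begin{para}\label{noaction}
Let $s\ne0$, and put $Y=W_s\setminus D$. Setting $x_1=1$, we have
$$Y=\{y_1y_2y_3y_4=x_2x_3(1+sx_2+sx_3)\}\subset\bA^4\times\Gm^2.$$
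This is a smooth open subset of $X_s$. Consider the finite birational morphism to $X_s$ from the disjoint union of $W_s$ and of the $X_{P'}$, where $P'$ runs over the other classes of maximal cells. Each wall lies in two maximal cells, so a general point in the image of any component of $D$ has two preimages. Hence the image of $D$ lies in the singular locus, and $Y$ is a connected component of the smooth locus of $X_s$.

Let a smooth connected group $K$ act on $X_s$. It preserves $Y$. By Rosenlicht's theorem (\cite{Ro}), every unit on $Y$ is an eigenfunction of $K$. So the morphism $(x_2,x_3)\colon Y\to\Gm^2$ is equivariant for an action of $K$ on $\Gm^2$ by translations. Its fiber is reducible exactly over the curve $1+sx_2+sx_3=0$, which no nontrivial translation preserves. Hence $x_2$ and $x_3$ are invariant under $K$, and there are infinitely many orbits. This proves (2) for $g=5$.
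\end{para}

\begin{para}\label{product}
For $g>5$, let $(B,\Theta_B)$ be a principally polarized abelian variety of dimension $g-5$. Take $X_s\times B$ with the divisor $\Theta_s\times B+X_s\times\Theta_B$. The fiber at $0$ is again a limit of principally polarized abelian varieties, and the argument of \ref{noaction} applies to $Y\times B$. Theorem \ref{t:five} is proved.
\end{para}

\section{Comparison with stable pairs, II}\label{s:cmp2}

We now deduce the statements of Section \ref{s:cmp1}.

\begin{para}
Part (2) of Theorem \ref{t:main} follows from Theorem \ref{t:rigid}, Corollary \ref{c:etale} and \ref{structure} (e). Part (3) follows from Theorem \ref{t:five}.

For (1), the locus of toric rank at most $4$ is open because the toric rank is upper semicontinuous. On it, $f$ is \'etale by Theorem \ref{t:rigid} and Corollary \ref{c:etale}. For each $k$-point of this locus, $G$ is the identity component of $\Aut(X)$ by Proposition \ref{p:lift}. So any isomorphism between the underlying pairs of two such points comes from a unique isomorphism in $\AP_g$. An \'etale morphism which is fully faithful on geometric points is an open immersion. This proves (1).
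\end{para}

\begin{para}
Finally, we prove Corollary \ref{c:main}. If $g\le4$, then by Theorem \ref{t:main} (1) and \ref{ksba}, $\AP_{g,\C}$ is an open substack of the moduli stack of stable pairs. It is also closed, since it is proper and the latter stack is separated.

If $g\ge5$, take the family of Theorem \ref{t:main} (3). Its fibers lie in $\cP^\varepsilon$ for $s$ in a Zariski neighborhood of $0$, and only the fiber at $0$ lies in the image of $f$. So the connected component which contains the principally polarized abelian varieties also contains stable pairs which are not semiabelic.
\end{para}

\begin{rem}
Rigidity is a sufficient condition for $f$ to be \'etale at a point. For $g\ge5$, we have not determined all pavings at which $f$ is \'etale.
\end{rem}

\end{document}
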